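\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}

\begin{document}
\title{Coarse index obstructions to positive scalar curvature\\
end in codimension two}
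\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the codimensions in which the coarse index of a complete spin
manifold always detects the $\hat A$-genus of a submanifold dual to a coarse
cohomology class. For the reduced Roe algebra this is codimension one only.
For the maximal Roe algebra it is codimensions one and two only.

In particular, the cohomological form of the maximal coarse Novikov conjecture
fails from degree three on, already for the Dirac operator of a $3$-manifold
of bounded geometry. In each dimension $n\ge4$ we obtain a simply connected
spin manifold with vanishing maximal coarse index whose coarse class contains
no metric of uniformly positive scalar curvature.

The proof combines property (T) with the Mautner phenomenon on a $2$-adic
homogeneous space.
\end{abstract}

\section{Introduction}

Many obstructions to positive scalar curvature on a spin manifold are found in
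two steps. Positive scalar curvature forces a $C^*$-algebraic index of the
Dirac operator to vanish, and a topological invariant is then read off from
this index. For closed manifolds one uses the index
$\alpha(M)\in K_*(C^*\pi_1(M))$ of Rosenberg \cite{Ros}, and for complete ones
the coarse index of Roe \cite{Roe93,Roe96}. Both have a reduced and a maximal
version, and the maximal one carries more information \cite{GWY}.

Extending a theorem of Gromov and Lawson \cite{GL}, Hanke, Pape and Schick
\cite{HPS} showed that the Rosenberg index of a $\pi_1$-injective submanifold
$N\subset M$ of codimension two with trivial normal bundle obstructs positive
scalar curvature on a closed spin manifold $M$ with $\pi_2(M)=0$. They asked
whether the index of $M$ itself sees this obstruction, and whether their method
reaches higher codimensions. For the maximal completion the first question was
answered positively by Kubota \cite{Kub}, see also Kubota and Schick
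\cite{KS}. Index obstructions of higher codimension are known under additional
hypotheses on the large scale geometry, see Engel \cite{Eng} and Engel and
Wulff \cite{EW}. Recently Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ}, building on
\cite{OA-psc}, proved that positive scalar curvature on a closed spin manifold
kills all higher $\hat A$-genera. Their argument deforms the metric, and it
does not decide what the index detects.

In this paper we answer the analogues of both questions for the coarse index of
a complete manifold. All manifolds have \emph{coarsely bounded geometry}, that
is, they are quasi-isometric to graphs of bounded degree. We write
$\ind_{\max}(D_M)$ and $\ind_{\red}(D_M)$ for the coarse indices of the Dirac
operator. The second is the image of the first. The condition on homotopy
groups is replaced by the following one.

\begin{definition}
A closed submanifold $N\subset M$ of codimension $q$ with trivialized normal
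bundle is \emph{coarsely essential} if its Thom class lies in the image of
Roe's character map $c\colon HX^q(M;\Z)\to H^q_c(M;\Z)$.
\end{definition}

In this case $\hat A(N)$ is the pairing of the Dirac class of $M$ with a coarse
cohomology class. If $\hat A(N)\neq0$, the Dirac class therefore has infinite
order in coarse K-homology. The cohomological form of the coarse Novikov
conjecture predicts that the coarse index is then non-zero.

\begin{theorem}\label{thm:main}
Let $N$ be any closed connected spin manifold and let $q\ge2$. There is a
complete connected spin manifold $M$ of coarsely bounded geometry which
contains $N$ as a coarsely essential submanifold of codimension $q$ and
satisfies
\[
 \ind_{\max}(D_M)=0\quad\text{if } q\ge3,\qquad\qquad
 \ind_{\red}(D_M)=0\quad\text{if } q=2 .
\]
One can choose $M$ with bounded curvature and positive injectivity radius.
Alternatively, if $q\ge3$ and $\dim M\ge4$, one can choose $M$ simply
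connected.
\end{theorem}

The bounds on $q$ are optimal. For $q=1$ the reduced index detects $\hat A(N)$
by the partitioned manifold index theorem \cite{Roe96}. The one remaining case
is settled by a coarse version of the argument in \cite{Kub,KS}.

\begin{theorem}\label{thm:two}
Let $M$ be a complete connected spin manifold of coarsely bounded geometry,
and let $N\subset M$ be coarsely essential of codimension two with
$\hat A(N)\ne0$. Then $\ind_{\max}(D_M)$ has infinite order.
\end{theorem}

\begin{remark}
Let $M$ be the universal covering of a closed manifold with
$\pi_2=\dots=\pi_q=0$. Then every class in $H^q_c(M;\Z)$ is in the image of
$c$. Indeed, tuples of at most $q+1$ points of a net can be filled by singular
simplices of controlled diameter, compatibly with faces. Evaluating a compactly
supported cocycle on these simplices gives a coarse cochain, which is closed
because $H^q(M;\Z)=0$. So for simply connected $N$ the hypotheses of
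\cite{HPS} make a lift of $N$ coarsely essential.
\end{remark}

\begin{remark}
OpenAI recently found kernel elements of infinite order for the reduced
\cite{OA-red} and the maximal \cite{OA-max} coarse assembly map. These are the
results closest to ours; we do not use them. Their spaces are coarse disjoint
unions of finite graphs. The Rips complexes of such a space have compact
components, so coarse cohomology pairs trivially with coarse K-homology. Hence
those kernel elements carry no non-zero coarse higher index, and they leave the
cohomological form of the conjecture open. It is this form which governs
submanifold obstructions. Theorems \ref{thm:main} and \ref{thm:two} disprove it
for Dirac operators and locate the first degree in which it fails.
\end{remark}

For closed simply connected spin manifolds of dimension at least five the real
index is the only obstruction to positive scalar curvature \cite{Sto}. Together
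with the width theorem of \cite{OA-width}, Theorem \ref{thm:main} shows that
this has no analogue for the coarse index (for the real case see Remark
\ref{rem:final}).

\begin{corollary}\label{cor:psc}
For each $n\ge4$ there is a complete simply connected spin $n$-manifold $M$ of
coarsely bounded geometry with $\ind_{\max}(D_M)=0$ such that no complete
metric in its coarse class has uniformly positive scalar curvature.
\end{corollary}

The proof of Theorem \ref{thm:main} starts from a manifold $W$ with boundary.
We replace each point of $W$ by a finite expander, whose size grows with the
distance from $\partial W$. The resulting space $X$ is twisted so that
$\partial W$ does not bound in its coarse homology. Averaging over the fibers
nevertheless maps the Roe algebra of $W$ to that of $X$, modulo compact
operators. So $\partial W$ does bound as far as the index can tell.

The use of Kazhdan projections against assembly maps goes back to Higson,
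Lafforgue and Skandalis \cite{HLS}. Our fibers are $2$-adic versions of the
levels of Roe's warped cones \cite{Roe05}. The averaging projections of warped
cones were introduced by Dru\c{t}u and Nowak \cite{DN}. Kitsios, Schick and
Vigolo \cite{KSV} used them to map the Roe algebra of a ray into the reduced
Roe algebra of the cone, and we extend this idea. For the maximal algebra
property (T) of the acting group is not enough, compare Toyota \cite{Toy}. The
additional ingredient is Proposition \ref{prop:rigid}, which uses contraction
to show that the average does not depend on the size of the fiber, in any
representation.

\begin{remark}\label{rem:closed}
Our manifolds are not constructed as universal coverings of closed manifolds,
and we do not settle the questions of \cite{HPS} for the Rosenberg index. The
reduced strong Novikov conjecture for groups is false \cite{OA-BC}; to our
knowledge the maximal one is open. Theorem \ref{thm:main} shows that an
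extension of Kubota's theorem to the reduced algebra, or to codimension three,
must use more than the coarse Thom class.
\end{remark}

\section{Kazhdan projections and the Mautner phenomenon}\label{sec:groups}

In this section we construct the group action which defines the fibers.
Throughout, $d=q-1\ge1$ and $\cO=\Z[\tau,\tau^{-1}]$. A bar denotes evaluation
at $\tau=1$.

\subsection{The groups}

The elementary group $\EL_3(\cO)$ has property (T) \cite{EJ}, and the pair
$(\EL_2(\cO)\ltimes\cO^2,\cO^2)$ has relative property (T) \cite{Sha}. For
countable groups these properties say that the group, respectively the
subgroup, has bounded orbits in every affine isometric action on a Hilbert
space \cite{BHV,Jol}. If a group is a product $A_1A_2\cdots A_r$ of subgroups
with bounded orbits, then it has bounded orbits. Hence
$\EL_3(\cO)\ltimes\cO^3$ has property (T), and so does every countable group
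which is a finite product of subgroups with property (T).

\begin{proposition}\label{prop:group}
There are a subgroup $H_0\subset\SL_m(\cO)$ for some $m$, an epimorphism
$\lambda=(a_1,\dots,a_d,w)\colon H_0\to\Z^{d}\times\Z$ and a group cocycle
$\kappa\colon H_0^d\to\cO$, where $h$ acts on $\cO$ by multiplication with
$\tau^{w(h)}$, such that
\begin{equation}\label{eq:kappa}
 \overline{\kappa(h_1,\dots,h_d)}=a_1(h_1)\cdots a_d(h_d).
\end{equation}
If $d\ge2$, the kernel of $\lambda$ has property (T).
\end{proposition}

\begin{proof}
For $d=1$ let $H_0$ consist of the matrices
$\left(\begin{smallmatrix}\tau^w&r\\0&1\end{smallmatrix}\right)\oplus(\tau^{-w})$
with $r\in\cO$ and $w\in\Z$. Put $\kappa=r$ and $a_1=\bar r$.

For $d=2$ let $H_0$ consist of the block diagonal matrices
\[
 \begin{pmatrix}\tau^w&u\\0&g\end{pmatrix}\oplus
 \begin{pmatrix}g&v\\0&1\end{pmatrix}\oplus
 \begin{pmatrix}1&\bar u&a_1&z\\0&\bar g&0&\bar v\\0&0&1&a_2\\0&0&0&1\end{pmatrix}
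 \oplus(\tau^{-w}),
\]
where $g\in\EL_3(\cO)$, $u\in\cO^3$ is a row, $v\in\cO^3$ is a column and
$w,a_1,a_2,z\in\Z$. This is a group. The coordinates $w,a_1,a_2$ are additive,
and the remaining coordinates of a product $hh'$ are
\[
 gg',\qquad \tau^wu'+ug',\qquad gv'+v,\qquad z+z'+\bar u\bar v'+a_1a_2'.
\]
The cochain $(h,h')\mapsto uv'$ is a cocycle, because
\[
 \tau^wu'v''-(\tau^wu'+ug')v''+u(g'v''+v')-uv'=0 .
\]
Therefore
\[
 \kappa(h,h')=z(hh')-z(h)-\tau^{w}z(h')-uv'
\]
is a cocycle as well, and $\overline{\kappa(h,h')}=a_1a_2'$.

Inside $\ker\lambda$ consider the subgroups $A=\{v=0,\,z=0\}$ and
$A'=\{u=0,\,z=0\}$. Both are isomorphic to $\EL_3(\cO)\ltimes\cO^3$. The set
$A'A$ contains all elements of $\ker\lambda$ with $z=0$. The central element
with coordinate $z$ is the commutator of $u=(z,0,0)\in A$ and
$v=(1,0,0)^T\in A'$. So $\ker\lambda$ is a finite product of copies of $A$ and
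$A'$ and has property (T).

For $d>2$ multiply this group by $\Z^{d-2}$, realized by unipotent
$2\times2$ blocks with entries $a_3,\dots,a_d$, and use the cocycle
$\kappa\cup a_3\cup\dots\cup a_d$.
\end{proof}

Put $F_0=\ker\lambda$ if $d\ge2$ and $F_0=\{1\}$ if $d=1$. With $\ell=m+3$ we
define
\[
 H=\left\{\begin{pmatrix}g&y\\0&h\end{pmatrix}\;;\;
 g\in\EL_3(\cO),\ y\in\cO^{3\times m},\ h\in H_0\right\}\subset\SL_\ell(\cO)
\]
and let $F$ be the normal subgroup given by $h\in F_0$. It is the product of
$F_0$ and $m$ copies of $\EL_3(\cO)\ltimes\cO^3$. So $F$ has property (T), and
in particular it is finitely generated. We pull $\lambda$ and $\kappa$ back to
$H$. Note that $F\subset\ker\lambda$, with equality if $d\ge2$.

\subsection{The action}

The group $G=\SL_\ell(\Q_2)$ has a cocompact lattice $\Gamma$ \cite{BH}. By
Selberg's lemma we may take $\Gamma$ torsion free. Its matrix entries generate
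a countable field $k$. We regard $H$ as a subgroup of $G$ by sending $\tau$ to
an element of $2\Z_2^\times$ which is transcendental over $k$. Then $H$ acts on
the compact space $Z=G/\Gamma$ and preserves its Haar probability measure.

\begin{lemma}\label{lem:free}
The action of $H$ on $Z$ is free.
\end{lemma}

\begin{proof}
An element $h$ with a fixed point is conjugate to some $\gamma\in\Gamma$. The
coefficients of its characteristic polynomial lie in $\cO\cap k=\Z$. By the
Cayley--Hamilton theorem the positive powers of $\gamma$ lie in a finitely
generated additive group of matrices, which is $2$-adically bounded. As
$\Gamma$ is discrete and torsion free, $\gamma=1$.
\end{proof}

Let $G_0=G$ and $G_n=\ker(\SL_\ell(\Z_2)\to\SL_\ell(\Z/2^n))$ for $n\ge1$. For
each $h\in G$ there is $c\ge0$ with
\begin{equation}\label{eq:lip}
 h^{\pm1}G_{n+c}\,h^{\mp1}\subset G_n\qquad\text{for all } n\ge0 .
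\end{equation}
We call the finitely many $G_n$-orbits in $Z$ the \emph{$n$-cells}. For a
subgroup $U\subset G$ let $e[U]$ be the projection onto the $U$-invariant
vectors of $L^2(Z)$, and put $e_n=e[G_n]$. Each $e_n$ has finite rank, and
$e_0$ is the projection onto the constants.

\begin{lemma}\label{lem:contract}
There are finitely many decreasing sequences of subgroups
$U^\nu_n\subset G_n$, $n\ge1$, and elements $f_\nu\in F$ such that for all
$n\ge1$
\[
 f_\nu U_n^\nu f_\nu^{-1}=U^\nu_{n+1}\qquad\text{and}\qquad
 e_n=\Big(\prod_\nu e[U^\nu_n]\Big)e_{n+1}.
\]
Moreover, every $F$-invariant vector in $L^2(Z)$ is constant.
\end{lemma}

\begin{proof}
Let $E_{ij}$ be the matrix units, and let $i\ne j$ with $\min(i,j)\le3$. The
group $\EL_3(\cO)\subset F$ contains the diagonal matrices with entries
$\tau,\tau^{-1},1$ in any order. One of them, say $f$, satisfies
$fE_{ij}f^{-1}=\tau E_{ij}$. We use the sequences
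$U_n=g(1+2^n\Z_2E_{ij})g^{-1}$ and the elements $gfg^{-1}$, where $g=1$ or
$g=1+E_{1r}\in F$ with $r\ne1$.

The quotient $G_n/G_{n+1}$ is the additive group
$\mathfrak{sl}_\ell(\mathbb F_2)$. For $j,r\neq1$ we have
\[
 (1+E_{1r})E_{j1}(1-E_{1r})=E_{j1}-E_{jr}+\delta_{jr}(E_{11}-E_{1r}).
\]
So the span of the images of our subgroups contains all $E_{jr}$ with $j\ne r$
and all $E_{11}-E_{rr}$. Hence these images generate the abelian group
$G_n/G_{n+1}$. Since this group acts on the range of $e_{n+1}$, the formula
for $e_n$ follows.

By Mautner's lemma an $F$-invariant vector is fixed by the groups
$1+\Q_2E_{ij}$ with $\min(i,j)\le3$, and these generate $G$.
\end{proof}

Consider sequences $(T_n)_{n\ge0}$ of operators on $L^2(Z)$. Let $\mathcal A$
be the $*$-algebra generated by the constant sequences $f\in F$ and by the
bounded sequences for which $T_n$ commutes with the characteristic functions of
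the $n$-cells. It contains the projections
\[
 e^{(j)}=(e_{n+j})_{n\ge0},\qquad j\ge1 .
\]
By \eqref{eq:lip} it also contains $he^{(j)}h^{-1}$ for $h\in H$ and large $j$.
Recall that the Kazhdan projection in $C^*_{\max}F$ acts in every unitary
representation as the projection onto the invariant vectors.

\begin{proposition}\label{prop:rigid}
Let $\mathcal A$ be mapped to a $C^*$-algebra by a unital $*$-homomorphism,
which we omit from the notation. Let $p$ be the image of the Kazhdan projection
of $F$, and put $P=e^{(1)}p$. Then
\begin{enumerate}[(i)]
\item $e^{(j)}p=P$ for all $j\ge1$,
\item $(he^{(j)}h^{-1})\,p=P$ for each $h\in H$ and all large $j$,
\item $P$ is a projection and $fP=P$ for all $f\in F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\nu$ and put $\pi^{(j)}=(e[U^\nu_{n+j}])_{n\ge0}\in\mathcal A$. We have
\[
 \pi^{(j)}\le\pi^{(j+1)}=f_\nu\pi^{(j)}f_\nu^{-1}.
\]
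As $pf_\nu=p$, the projection $\pi^{(j+1)}-\pi^{(j)}$ has zero compression by
$p$. Therefore $\pi^{(j)}p=\pi^{(j+1)}p$. Next, $\pi^{(j)}$ commutes with
$e^{(j+1)}$, since $G_{n+j}$ normalizes $G_{n+j+1}$, and
$e^{(j+1)}\le\pi^{(j+1)}$. Hence
\[
 \pi^{(j)}e^{(j+1)}p=e^{(j+1)}\pi^{(j)}p=e^{(j+1)}\pi^{(j+1)}p=e^{(j+1)}p .
\]
This holds for every $\nu$. Lemma \ref{lem:contract} now gives
$e^{(j)}p=e^{(j+1)}p$, which proves (i).

For large $j$ the projection $e'=he^{(j)}h^{-1}$ satisfies
$e^{(1)}\le e'\le e^{(2j)}$ by \eqref{eq:lip}. So
$e'p=e'e^{(2j)}p=e'e^{(1)}p=P$, which is (ii).

For $f\in F$ we obtain $fP=(fe^{(j)}f^{-1})fp=P$. Thus $P=pP=pe^{(1)}p$ is
self-adjoint, and $P^2=e^{(1)}pP=P$.
\end{proof}

\section{Coarse cohomology, coarse index, and codimension two}

We recall the definitions and then prove Theorem \ref{thm:two}. Our references
are \cite{Roe93,GWY,WY}.

\subsection{The coarse index}

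Let $Y$ be the vertex set of an infinite connected graph of bounded degree. Let
$\cH=\bigoplus_{y\in Y}\cH_y$ with separable infinite dimensional summands. We
write $\D[Y]$ for the $*$-algebra of bounded operators of finite propagation on
$\cH$, and $\C[Y]$ for the ideal of those with compact matrix entries. The Roe
algebras $C^*_{\red}(Y)$ and $C^*_{\max}(Y)$ are the completions of $\C[Y]$ in
the operator norm and in the largest $C^*$-norm. The symbol $\bullet$ stands
for either subscript.

The algebra $\D[Y]$ acts on $C^*_\bullet(Y)$ by multipliers. Indeed, each of
its elements is a finite sum of operators $T$ with at most one non-zero entry
in each row and column. For such $T$ the operator $\|T\|^2-T^*T$ has a
positive square root of propagation zero, so $T$ acts with norm at most
$\|T\|$.

Let $P_R(Y)$ be the Rips complex. The coarse K-homology $KX_*(Y)$ is the direct
limit of the locally finite K-homology groups $K_*(P_R(Y))$. The assembly map
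\[
 \mu_\bullet\colon KX_*(Y)\to K_*(C^*_\bullet(Y))
\]
is natural for coarse maps. The elements of $\C[Y]$ with finitely many non-zero
entries are dense in an ideal $\cK\subset C^*_\bullet(Y)$, a copy of the
compact operators. A generator of $K_0(\cK)$ maps to the assembled class of a
point. This class is zero, because $Y$ contains a proper ray. Consequently
\begin{equation}\label{eq:inj}
 K_*(C^*_\bullet(Y))\to K_*(C^*_\bullet(Y)/\cK)\quad\text{is injective.}
\end{equation}

A \emph{coarse $q$-cocycle} is a function $\theta\colon Y^{q+1}\to\Z$ which is
closed for the Alexander--Spanier coboundary $\delta$ and which, for each $R$,
vanishes on all but finitely many tuples of diameter at most $R$. It defines a
class in $HX^q(Y;\Z)$ and compatible classes in $H^q_c(P_R(Y);\Z)$.

Let $M$ be a complete spin manifold quasi-isometric to $Y$. For large $R$ the
quasi-isometry is close to a proper continuous map $f\colon M\to P_R(Y)$. Then
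\[
 c(\theta)=f^*\theta,\qquad \ind_\bullet(D_M)=\mu_\bullet(f_*[M]),
\]
where $[M]$ is the K-homology class of the Dirac operator.

\subsection{Non-vanishing in codimension two}

\begin{proof}[Proof of Theorem \ref{thm:two}]
As $\hat A(N)\ne0$, the dimension of $M$ is even. Take for $Y$ a net in $M$,
with a Borel partition of $M$ into uniformly bounded sets $M_y$ with non-empty
interior. Let $\cH_y$ consist of the $L^2$-spinors on $M_y$. Let $\theta$ be a
coarse cocycle such that $c(\theta)$ is the Thom class of $N$. Then
$\theta=\delta\beta$ with $\beta(y,y')=\theta(y_0,y,y')$. In particular
$c(\theta)$ maps to zero in $H^2(M;\Z)$, so $M$ is not compact. For each $R$,
the identity
\begin{equation}\label{eq:beta}
 \beta(y,y')+\beta(y',y'')=\beta(y,y'')
\end{equation}
holds for all but finitely many triples of diameter at most $R$.

Let $A=C(S^1)$ with its unitary generator $\zeta$. Remove from $M$ the interior
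of a large compact domain with smooth boundary $\Sigma$, and call the rest
$M_+$. Cover $M_+$ by the $2$-neighborhoods of the sets $M_y$. By
\eqref{eq:beta} the transition functions $\zeta^{\beta(y,y')}$ define a flat
Hilbert $A$-module bundle $\cV$ on $M_+$. Its holonomy is a class
$[\beta]\in H^1(M_+;\Z)$, which the connecting map sends to $\pm c(\theta)$.
Identify $K_1(A)$ with $\Z$. The index theorem for families and Stokes' theorem
give
\begin{equation}\label{eq:family}
 \ind(D_{\Sigma,\cV})=\pm\langle\hat A(T\Sigma)\cup[\beta],[\Sigma]\rangle
 =\pm\int_M\hat A(TM)\cup c(\theta)=\pm\hat A(N).
\end{equation}

For $T\in\D[Y]$ let $\Psi(T)$ be the operator on $\cH\otimes A$ with entries
$T_{yy'}\otimes\zeta^{\beta(y,y')}$. By \eqref{eq:beta}, the map $\Psi$
preserves products and adjoints up to finitely many entries. It therefore
induces a $*$-homomorphism from $\C[Y]$ to the Calkin algebra $\mathcal Q$ of
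the Hilbert $A$-module $\cH\otimes A$. This extends to $C^*_{\max}(Y)$.

Choose a normalizing function $\chi$ whose Fourier transform is supported in
$[-1,1]$. The class $\ind_{\max}(D_M)$ is a difference of idempotents given by
universal polynomials in $\chi(D_M)$ and the grading. Let $M'$ be the double of
$M_+$, smoothed near $\Sigma$, and extend $\cV$ to $M'$. By finite propagation
speed, $\Psi(\chi(D_M))$ agrees with $\chi(D_{M',\cV})$ on $M_+$ outside a
compact set. Hence $\Psi_*\ind_{\max}(D_M)\in K_0(\mathcal Q)$ is the image of
the coarse index of $D_{M',\cV}$ under compression to $M_+$.

Compression followed by the boundary map
$\partial\colon K_0(\mathcal Q)\to K_1(A)$ is the homomorphism associated with
the partition of $M'$ along $\Sigma$. The partitioned manifold index theorem
with coefficients \cite{Zad,SZ} thus gives
\[
 \partial\Psi_*\ind_{\max}(D_M)=\pm\ind(D_{\Sigma,\cV}).
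\]
By \eqref{eq:family} this is a non-zero integer.
\end{proof}

\section{Coarsely essential submanifolds and vanishing index}

We keep the notation of Section \ref{sec:groups}. From now on $\bullet=\max$
if $d\ge2$ and $\bullet=\red$ if $d=1$.

\subsection{The space}

Give $W=T^d\times\R\times[0,\infty)$ the metric
\[
 4^{\sqrt{1+s^2}+t}\,g_{T^d}+ds^2+dt^2 ,
\]
where $T^d=\R^d/\Z^d$ is flat. We use the following graph $B$ as a model of
$W$. Its vertices are the triples $b=(Q,s,t)$, where $s\in\Z$,
$t\in\Z_{\ge0}$, and $Q\subset[0,1]^d$ is a closed dyadic cube of side
$2^{-|s|-t-2}$. Two vertices $b,b'$, possibly equal, are adjacent if
$|s-s'|\le1$, $|t-t'|\le1$ and $Q\cap(Q'+a)\ne\emptyset$ for some $a\in\Z^d$.
This $a$ is unique, and we put
\[
 \lambda(b,b')=(a,s-s')\in\{-1,0,1\}^{d+1}.
\]
Let $\partial B$ be the subgraph $\{t=0\}$ with its own path metric. The boxes
$Q\times[s,s+1]\times[t,t+1]$ cover $W$ and are uniformly bi-Lipschitz to a
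unit cube. So $B$ and $\partial B$ have bounded degree and are quasi-isometric
to $W$ and $\partial W$.

Fix a finite symmetric set $S\subset H$ which contains $1$ and generators of
$F$ and satisfies $\lambda(S)=\{-1,0,1\}^{d+1}$.

\begin{definition}
The vertices of the graph $X$ are the pairs $x=(b,C)$, where
$b=(Q,s,t)\in B$ and $C\subset Z$ is a $t$-cell. An element $h\in S$ is a
\emph{label} of $(x,x')$ if $b$ and $b'$ are adjacent,
$\lambda(h)=\lambda(b,b')$ and $C\cap hC'\ne\emptyset$. Two vertices are
adjacent if they have a label.
\end{definition}

An $n$-cell is a union of a number of $(n+1)$-cells which is bounded
independently of $n$. By \eqref{eq:lip} it follows that $X$ has bounded degree.
The only $0$-cell is $Z$, so we have an inclusion
$\iota\colon\partial B\to X$ onto the subgraph $\{t=0\}$.

\begin{lemma}\label{lem:pi1}
The graph $X$ is connected, and $\pi_1(X)$ is normally generated by loops of
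bounded length.
\end{lemma}

\begin{proof}
Let $r_n\colon X\to X$ replace $t$ by $\min(t,n)$, and replace $Q$ and $C$ by
the cube and the cell of the new size which contain them. This map preserves
labels, and $1$ is a label of $(r_n(x),r_{n+1}(x))$. So every vertex is
connected to $\partial B$, and every loop can be moved into $\partial B$ across
loops of length at most four. Both claims hold for $\partial B$, because
$\partial W$ is connected and has finitely generated fundamental group.
\end{proof}

\begin{lemma}\label{lem:loops}
For each $R$ there is $n$ with the following properties.
\begin{enumerate}[(i)]
\item Along a closed path of length at most $R$ in $B$ which starts at a vertex
with $|s|+t\ge n$, the values of $\lambda$ add up to zero.
\item Along a closed path of length at most $R$ in $X$ which starts at a vertex
with $t\ge n$, any choice of labels has product $1$.
\end{enumerate}
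\end{lemma}

\begin{proof}
In (i) the sum has the form $(a,0)$. The path lifts to a chain of at most $R+1$
touching cubes from $Q$ to $Q+a$, each of side at most $2^{2R-n}$. For large
$n$ this forces $a=0$.

In (ii) let $g$ be the product, and let $c$ satisfy \eqref{eq:lip} for all
$h\in S$. Choose a point in each cell along the path, with the same point $z$
at both ends. Induction along the path shows that $gz$ and $z$ lie in the same
$(n-R-cR)$-cell. For $g\ne1$ the sets $\{z\in Z\,;\,gz\in G_jz\}$ are compact
and decrease with $j$. Their intersection is empty by Lemma \ref{lem:free}, so
one of them is empty. Since only finitely many $g$ occur, (ii) holds for large
$n$.
\end{proof}

\subsection{The coarse cohomology class}

\begin{proposition}\label{prop:cocycle}
There is a coarse $q$-cocycle $\theta$ on $X$ such that $c(\iota^*\theta)$
generates $H^q_c(\partial W;\Z)\cong\Z$.
\end{proposition}

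\begin{proof}
For $x,x'\in X$ choose a shortest path from $x$ to $x'$ and labels along it.
Let $h(x,x')\in H$ be their product. Then $w(h(x,x'))=s(x)-s(x')$. For
$s\in\Z$ define
\[
 \varepsilon_s\colon\cO\to\Z,\qquad
 \varepsilon_s\Big(\sum_i r_i\tau^i\Big)=\sum_{i\le s}r_i .
\]
We have $\varepsilon_s(\tau^jr)=\varepsilon_{s-j}(r)$. Put
\[
 \varphi(x_0,\dots,x_d)=\varepsilon_{s(x_0)}
 \Big(\kappa\big(h(x_0,x_1),\dots,h(x_{d-1},x_d)\big)\Big),
 \qquad \theta=\delta\varphi .
\]
Fix $R$ and consider tuples of diameter at most $R$. On these $h$, and hence
$\kappa$, takes only finitely many values. For $n$ large in terms of $R$ we
have the following three facts.

If $t(x_0)\ge n$, then $h(x_i,x_j)h(x_j,x_l)=h(x_i,x_l)$ by Lemma
\ref{lem:loops}(ii). Moreover
$\varepsilon_{s(x_1)}(r)=\varepsilon_{s(x_0)}(h(x_0,x_1)\cdot r)$. So
$\delta\varphi(x_0,\dots,x_q)$ is obtained by applying $\varepsilon_{s(x_0)}$
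to a value of the group coboundary of $\kappa$, and it vanishes.

If $s(x_0)\le-n$, then $\varphi$ vanishes on all faces of the tuple.

If $s(x_0)\ge n$, then $\varepsilon_s$ agrees with evaluation at $\tau=1$ on
all values which occur. By \eqref{eq:kappa}, on all faces of the tuple
\begin{equation}\label{eq:cup}
 \varphi=(a_1\circ h)\cup\dots\cup(a_d\circ h).
\end{equation}
The factors are closed there by Lemma \ref{lem:loops}(i), so again
$\delta\varphi=0$.

These three cases cover all but finitely many $x_0$. Hence $\theta$ is a coarse
cocycle.

On the edges of $\partial B$ the cochain $(a_1,\dots,a_d)\circ h$ is the
transition cocycle of the covering $\R^d\times\R\to T^d\times\R$. So
$\iota^*\varphi$ represents a generator of $H^d(T^d;\Z)$ on the end $s\gg0$, by
\eqref{eq:cup}, and it is zero on the end $s\ll0$. Its coboundary therefore
generates $H^{d+1}_c(T^d\times\R;\Z)$.
\end{proof}

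\subsection{The vanishing theorem}

By Proposition \ref{prop:cocycle} the fundamental class of $\partial W$
survives in $X$, although it dies in $B$. The K-theory of the Roe algebras
behaves in the opposite way.

\begin{theorem}\label{thm:vanishing}
Every class in the kernel of
$K_*(C^*_{\max}(\partial B))\to K_*(C^*_{\max}(B))$ is mapped to zero by
$\iota_*\colon K_*(C^*_{\max}(\partial B))\to K_*(C^*_\bullet(X))$.
\end{theorem}

\begin{proof}
We realize $\C[B]$ on $\cH_B=\ell^2(B)\otimes\ell^2$, and $\C[X]$ on
\[
 \cH_B\otimes L^2(Z)=\bigoplus_{(b,C)\in X}\ell^2\otimes L^2(C).
\]
Then $\iota_*$ is induced by $T\mapsto T\otimes e_0$. By \eqref{eq:inj} it
suffices to construct a $*$-homomorphism
\[
 \Phi\colon\C[B]\to C^*_\bullet(X)/\cK\qquad\text{with}\qquad
 \Phi(T)=T\otimes e_0\ \text{ for } T\in\C[\partial B].
\]
Indeed, $\Phi$ then extends to $C^*_{\max}(B)$ by the universal property.

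Let a sequence $(T_n)\in\mathcal A$ act as $T_{t(b)}$ on the copy of $L^2(Z)$
over $b$. The generators of $F$ have propagation at most one, and the other
generators of $\mathcal A$ have propagation zero. So $\mathcal A$ maps to
$\D[X]$ and from there to the multiplier algebra of $C^*_\bullet(X)$. We obtain
multipliers $p$ and $P$ as in Proposition \ref{prop:rigid}.

\smallskip
\emph{Step 1.} Call $T\otimes h$ \emph{admissible} if $T\in\C[B]$, $h\in H$ and
$T\otimes h\in\D[X]$. We claim that then $(T\otimes h)P\in C^*_\bullet(X)$ and
\begin{equation}\label{eq:commute}
 (T\otimes h)P=P(T\otimes h).
\end{equation}
Each $e_n$ has finite rank, so $(T\otimes h)e^{(1)}\in\C[X]$. This proves the
first claim. It also shows that $(T\otimes h)P\in\cK$ if $T$ has only finitely
many non-zero entries.

For $f\in F$ we have $(T\otimes h)f=(hfh^{-1})(T\otimes h)$. Conjugation by $h$
is an automorphism of $F$, and it fixes the Kazhdan projection. By continuity
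$T\otimes h$ commutes with $p$. Splitting $T$ into finitely many summands, we
may assume that $t(b)-t(b')$ has a constant value $i$ on its non-zero entries
$T_{bb'}$. For large $j$ we then have in $\D[X]$
\[
 (T\otimes h)\,e^{(j)}=(he^{(j-i)}h^{-1})(T\otimes h).
\]
Multiply this by $p$ from the right. Parts (i) and (ii) of Proposition
\ref{prop:rigid} turn it into \eqref{eq:commute}.

\smallskip
\emph{Step 2.} For $b,b'\in B$ choose a shortest path $b=b_0,\dots,b_l=b'$ and
elements $h_i\in S$ with $\lambda(h_i)=\lambda(b_{i-1},b_i)$. Put
$\eta(b,b')=h_1\cdots h_l$. For each $z\in Z$, the cells of the points
$h_{i+1}\cdots h_lz$ lift this path to $X$. Hence, for $T\in\C[B]$, the
operator $\widetilde T$ with entries
\[
 \widetilde T_{bb'}=T_{bb'}\otimes\eta(b,b')
\]
has propagation at most that of $T$. Sorting the entries by the value of $\eta$
writes $\widetilde T$ as a finite sum of admissible operators. We define
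\[
 \Phi(T)=\widetilde TP \mod\cK .
\]

If $d=1$, we work with the reduced algebra. Then $P=1\otimes e_0$ by the last
assertion of Lemma \ref{lem:contract}. So $\widetilde TP=T\otimes e_0$ for all
$T$, and the proof is complete. From now on let $d\ge2$, so that
$F=\ker\lambda$.

\smallskip
\emph{Step 3.} We show that $\Phi$ is a $*$-homomorphism. By
\eqref{eq:commute} we have
$(\widetilde TP)(\widetilde{T'}P)=\widetilde T\widetilde{T'}P$. Sort the terms
$T_{bb'}T'_{b'b''}$ by the values of
\[
 g=\eta(b,b')\eta(b',b'')\qquad\text{and}\qquad h=\eta(b,b'').
\]
This gives a finite sum
\[
 \widetilde T\widetilde{T'}-\widetilde{TT'}
 =\sum_{g,h}\big(A_{g,h}\otimes g-A_{g,h}\otimes h\big)
\]
of admissible operators. If $\lambda(g)\ne\lambda(h)$, then $A_{g,h}$ has only
finitely many non-zero entries by Lemma \ref{lem:loops}(i). The product of this
summand with $P$ lies in $\cK$. Otherwise $f=h^{-1}g$ belongs to $F$, and
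Proposition \ref{prop:rigid}(iii) gives
\[
 (A_{g,h}\otimes g)P=(A_{g,h}\otimes h)fP=(A_{g,h}\otimes h)P .
\]
So $\Phi$ is multiplicative. The same argument with $g=\eta(b',b)^{-1}$ and
$h=\eta(b,b')$ shows that $\Phi$ preserves adjoints.

\smallskip
\emph{Step 4.} Let $\Pi$ be the projection of $\cH_B$ onto the summands with
$t=0$. There is only one $0$-cell. So $L\mapsto\Pi\otimes L$ maps the
$C^*$-algebra of all bounded operators on $L^2(Z)$ into $\D[X]$. The resulting
homomorphism to the multiplier algebra is automatically continuous. Hence
$(\Pi\otimes1)p$ is the image of the projection onto the $F$-invariant vectors
in $L^2(Z)$. By Lemma \ref{lem:contract} we conclude that
$(\Pi\otimes1)P=\Pi\otimes e_0$. For $T\in\C[\partial B]$ it follows that
$\widetilde TP=\widetilde T(\Pi\otimes e_0)=T\otimes e_0$, as required.
\end{proof}

\subsection{The manifolds}

\begin{proof}[Proof of Theorem \ref{thm:main}]
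Let $M_0=\partial W\times N$ with the product metric and the spin structure
induced from $W\times N$. Identify $N$ with a fiber $\{*\}\times N$, which has
codimension $q$ and trivial normal bundle. The manifold $M_0$ is
quasi-isometric to $\partial B$, so it defines a class
$\xi\in KX_*(\partial B)$. The spin manifold $W\times N$ has boundary $M_0$ and
maps properly to a Rips complex of $B$. Hence $\xi$ maps to zero in $KX_*(B)$.
Theorem \ref{thm:vanishing} and naturality of the assembly map give
\begin{equation}\label{eq:zero}
 \mu_\bullet(\iota_*\xi)=0\in K_*(C^*_\bullet(X)).
\end{equation}
By Proposition \ref{prop:cocycle}, after a change of sign, $\theta$ pulls back
to the Thom class of $N$ in $M_0$.

We now change $M_0$ by a bordism so that it becomes quasi-isometric to $X$. Add
a round unit sphere for each vertex of $X\setminus\partial B$. For each edge of
$X$ outside $\partial B$ perform an oriented $0$-surgery which joins the
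corresponding spheres, or the corresponding sphere and box of $M_0$. Since $X$
has bounded degree, we can use disjoint balls of one fixed radius which avoid
$N$, and tubes of one fixed size. The result $M_1$ is connected and complete,
has bounded curvature and positive injectivity radius, and is quasi-isometric
to $X$.

Suppose that $q\ge3$ and $n=\dim M_1\ge4$. By Lemma \ref{lem:pi1}, the group
$\pi_1(M_1)$ is normally generated by loops of bounded length based at the
points of a net. At each point these fall into finitely many homotopy classes.
Represent them by a locally finite family of disjoint embedded circles of
bounded length which avoid $N$. Surgery on these circles, with framings for
which the spin structure extends, gives a simply connected manifold $M_2$. We
keep the metric outside thin tubular neighborhoods of the circles. Their
boundaries have intrinsic diameter at most some constant $L$. On each inserted
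piece $D^2\times S^{n-2}$ we use a product collar of length $L$, closed by a
cap which lies within distance one of its boundary. The inserted pieces have
bounded diameter and create no shortcuts. So $M_2$ is again quasi-isometric to
$X$.

Let $M$ be $M_1$ or $M_2$. The trace $V$ of the construction is a spin bordism
from $M_0$ to $M$ which contains $N\times[0,1]$. It arises from
$M_0\times[0,1]$ by attaching a locally finite family of handles of index less
than $q$. Their attaching spheres have bounded diameter in $X$. Hence for large
$R$ the map $M_0\to P_R(X)$ extends to a proper map $f\colon V\to P_R(X)$ which
sends each handle into a simplex and restricts to a quasi-isometry on $M$. By
bordism invariance $f_*[M]=\iota_*\xi$, and \eqref{eq:zero} gives
$\ind_\bullet(D_M)=0$.

Finally, $H^q_c(V,M_0;\Z)=0$ because of the indices of the handles. So
restriction from $H^q_c(V;\Z)$ to $H^q_c(M_0;\Z)$ is injective. It follows that
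$f^*\theta$ is the Thom class of $N\times[0,1]$. Restricting to $M$, we see
that $N\subset M$ is coarsely essential.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:psc}]
Let $M$ be the simply connected manifold of Theorem \ref{thm:main} for $q=n$
and $N$ a point. Then $\int_Mc(\theta)=\pm1$. We use the following theorem of
\cite{OA-width}: a complete connected $n$-manifold, $n\ge4$, with scalar
curvature at least one admits a continuous map to a simplicial complex of
dimension at most $n-2$ whose fibers have uniformly bounded diameter.

Suppose that a complete metric in the coarse class of $M$ has uniformly
positive scalar curvature. We obtain such a map, with fibers of diameter at
most some $L$ in the original metric. Every compact domain $K\subset M$ then
has an open cover of multiplicity at most $n-1$ by sets of diameter at most
$L+1$. Send the vertices of its nerve to nearby points of $X$. For some $R$
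independent of $K$, this gives a map $K\to P_R(X)$ which factors through the
nerve and is linearly homotopic to $f|_K$. The cocycle $\theta$ has compact
support in $P_R(X)$. If $K$ is large, the homotopy keeps $\partial K$ away from
this support. As the nerve has dimension less than $n$, we get
$\int_Mc(\theta)=0$, a contradiction.
\end{proof}

\begin{remark}\label{rem:final}
We close with three comments.
\begin{itemize}
\item The proof of Theorem \ref{thm:main} does not use complex scalars. It
applies without change to real Roe algebras and real K-homology, so the real
coarse indices of our manifolds vanish as well.
\item If $\hat A(N)\ne0$, no homomorphism $K_*(C^*_\bullet(M))\to\R$ can send
the index of our manifold $M$ to the index of $N$. So wrong way maps like
those of \cite{Eng,EW} need hypotheses beyond a coarse Thom class from
codimension two on in the reduced case, and from codimension three on in the
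maximal case.
\item To approach the questions in Remark \ref{rem:closed} along these lines,
one would first have to embed $X$ coarsely into a finitely generated group.
Graphical small cancellation does not apply directly, because the relations of
$F$ produce short cycles everywhere in $X$. We do not know whether such an
embedding exists.
\end{itemize}
\end{remark}

\end{document}
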